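\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\ms{\medskip}
\def\nin{\noindent}
\def\E{{\mathcal E}}
\def\N{{\mathcal N}}
\def\OO{{\mathcal O}}
\def\P{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\dv{d^{\vee}}
\def\tD{\widetilde D}
\def\vol{{\rm vol}}
\def\ep{\varepsilon}

\begin{document}
\title[Boundedness and vanishing cycles]
{Boundedness of projective manifolds with vanishing cohomology of given rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the degree of a smooth complex projective variety is bounded in
terms of its dimension and the rank of the vanishing cohomology of a
hyperplane section, provided that this rank is not zero. So in each dimension
only finitely many families of embedded manifolds have a given positive number
of independent vanishing cycles. The bound is explicit, and is polynomial in
the number of vanishing cycles modulo 2. As an application, the very ample
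vector bundles of rank $m$ on $m$-folds with a given top Chern number $c\ge2$
form a bounded family.
\end{abstract}

\maketitle

\centerline{\bf Introduction}

\bigskip\nin
Let $Y$ be a connected smooth complex projective variety of dimension $n\ge2$
with a very ample line bundle $L$. For a smooth $Y_s\in|L|$, let $V$ be the
subgroup of $H_{n-1}(Y_s,\Z)/{\rm torsion}$ generated by the vanishing cycles.
Its rank is
$$r=b_{n-1}(Y_s)-b_{n-1}(Y).$$
Katz [13] showed that $r>0$ if $L$ is a high power of an ample line bundle.
Dimca and Saito ([6], Th.~6) showed that $r>0$ as soon as $L$ is a product of
two very ample line bundles, except for $(\P^n,\OO(2))$ with $n$ even.
The pairs $(Y,L)$ with small $r$ have been classified in low dimensions: see
Zak [21] and Lanteri and Struppa [16] for $r=0$, Lvovski [18] for threefolds
with $r=1$, and Fedorov [8] for threefolds with $r=2$. We know of no earlier
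finiteness statement valid in arbitrary dimension. We prove that $r$, once it
is nonzero, bounds the pair $(Y,L)$.

Let $\dv$ be the number of singular members of a Lefschetz pencil in $|L|$.
Let $\Delta\subset V/2V$ be the set of classes of vanishing cycles, and put
$$k=\#\Delta\le 2^r.$$

\ms\nin
{\bf Theorem~1.} {\it If $r>0$, then}
$$\dv\le(100\,nk)^{2n+2},\qquad L^n\le(100\,nk)^{2(n+1)^2}.$$

\ms
In particular, either $r=0$ or
$$r\ge\frac{\log_2L^n}{2(n+1)^2}-\log_2(100\,n).\leqno(0.1)$$
There is no hypothesis on the Kodaira dimension, on the other Betti numbers, or
on the divisibility of $L$. We call a set of pairs $(Y,L)$ {\it bounded} if all
of them occur among the fibers of a single smooth projective family, endowed
with a line bundle, over a base of finite type.

\ms\nin
{\bf Corollary~1.} {\it For each $n\ge2$ and $r\ge1$, the pairs $(Y,L)$ with
these invariants form a bounded set. Hence they have only finitely many
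deformation types, vanishing lattices, and monodromy groups.}

\ms
The case $r=0$ must be excluded, since it contains all scrolls over curves.
It also contains the other dual defective manifolds (see [7], [9]), and we do
not classify it. In the following two situations no exception is needed.

\ms\nin
{\bf Corollary~2.} {\it Fix $n$ and $b$. Consider the pairs $(Y,L)$ such that
$Y$ is not uniruled, or $L$ is a product of two very ample line bundles.
Those with $r\le b$, and a fortiori those with $b_{n-1}(Y_s)\le b$, form a
bounded set.}

\ms
Thus only finitely many families of non-uniruled manifolds have a hyperplane
section of a given homotopy type.

Theorem~1 comes from two estimates in opposite directions. Embed $Y$ in $\P^N$
with $N=2n+1$. Let $S$ be the dual projective space, with hyperplane class $H$,
and let $D\subset S$ be the dual variety. The sets $\Delta$ form a connected
covering of $S\setminus D$. It extends to a finite morphism $Z\to S$ of degree
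$k$ with $Z$ normal, whose ramification divisor is denoted by $R_Z$. We say
that a Weil $\Q$-divisor is {\it $\Q$-effective} if it is $\Q$-linearly
equivalent to an effective one.

\ms\nin
{\bf Theorem~2.} {\it Assume that two vanishing cycles have odd intersection
number. Put $\lambda=N^2(10Nk)^N$. Then
$\lambda R_Z-\bigl(\dv-\lambda(N-1)\bigr)H$ is $\Q$-effective on $Z$.}

\ms\nin
{\bf Theorem~3.} {\it Assume that $D$ is a hypersurface, and let $\tD$ be its
normalization. If $K_{\tD}+(N+1-t)H$ is $\Q$-effective for some $t\in\Q$, then
$t\le3^n(n+1)$.}

\ms
The link between them is that a node has a distinguished vanishing cycle. This
cycle remains single-valued on a ball in $S$ whose radius is a fixed multiple of
the cube of the Hessian, however the other singularities behave. So $D$ lifts
to $Z$ together with a neighborhood of controlled width. We use this first to
count pluricanonical forms on a covering of $Z$, which gives Theorem~2, and then
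to restrict the divisor of Theorem~2 to $\tD$.

Counting sections by their expansions along a subvariety is an old method of
Siegel and Andreotti [1]. The use of a lifted neighborhood of the branch divisor
to control a covering comes from Nori's work on plane curves [20].

Applying Theorem~1 to projective bundles, we obtain the following. Here a vector
bundle $\E$ is very ample if $\OO_{\P(\E)}(1)$ is.

\ms\nin
{\bf Theorem~4.} {\it Let $\E$ be a very ample vector bundle of rank $e$ on a
smooth projective variety $M$ of dimension $m\ge e\ge2$. Let $W$ be the zero
locus of a general section. For fixed $m$ and a fixed positive value of
$b_{m-e}(W)-b_{m-e}(M)$, the pairs $(M,\E)$ form a bounded set. In particular
this holds for the pairs with $e=m$ and $c_m(\E)=c\ge2$, and for these}
$$\deg\P(\E)\le(400\,mc^2)^{8m^2}.$$

\ms
For $m=2$, bounds of this kind come from Bogomolov's instability theorem, see
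[3], [4].

\ms
Section~1 collects what we need about the conormal variety and the vanishing
cycles. Section~2 contains the proofs of Theorems~2 and 3, and Section~3 those of
Theorem~1 and its corollaries. Theorem~4 is proved in Section~4.

\section{Preliminaries}

\nin
{\bf 1.1.~Conormal variety.}
By a general projection or a linear inclusion we have $Y\subset\P^N$ with
$N=2n+1$ and $L=\OO_Y(1)$. This does not change $r$, $k$, $\dv$. We allow $Y$ to
lie in a hyperplane. Pull-backs of $L$ and $H$ are denoted by the same letters.

Let $P\subset Y\times S$ be the set of $(x,s)$ such that the hyperplane $s$
contains the tangent space of $Y$ at $x$. It is a $\P^n$-bundle over $Y$, so it
is smooth of dimension $N-1$. The projection $\pi:P\to S$ has image $D$. In
dual homogeneous coordinates we have on $P$
$$\textstyle\sum x_is_i=0,\qquad\sum x_i\,ds_i=0.\leqno(1.1.1)$$
The kernel of $d\pi$ at $(x,s)$ is the kernel of the Hessian of $s|_Y$ at $x$.

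Until the end of (3.1) we assume that $D$ is a hypersurface. This holds if
$r>0$. Then $\deg D=\dv\ge2$, the map $P\to D$ is birational, and for general
$s\in D$ the only singularity of $Y_s$ is one node, see [13], [15].

The Hessian is a symmetric form on $T_Y$ with values in $L+H$. Let $R$ be the
divisor of its determinant on $P$. Since $P$ is the zero scheme of a section of
$J_1(L)\otimes H$ on $Y\times S$, we get
$$\aligned R&\sim2K_Y+n(L+H),\\
K_{P/S}:=K_P+(N+1)H&\sim2K_Y+(n+1)(L+H)\sim R+L+H.\endaligned\leqno(1.1.2)$$
Outside $R$ the map $\pi$ is an immersion. Its conormal bundle there is the
restriction of the subbundle $\OO_P(-L-H)\subset\pi^*\Omega^1_S$ spanned by
$\sum x_i\,ds_i$.

A prime divisor on $P$ is called {\it contracted} if its image in $S$ has
dimension $<N-2$. Such a divisor is a component of $R$.

The differential of an equation of $D$ gives a nonzero section of $(\dv-1)H-L$
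on $P$. As $L$ and $H$ are nef, it follows that
$$\deg Y=(L^nH^n)_P\le(\dv-1)^n(H^{2n})_P\le(\dv)^{n+1}.\leqno(1.1.3)$$

\ms\nin
{\bf 1.2.~Vanishing cycles.}
We use the following facts, see [15]. The vanishing cycles form one orbit of the
monodromy group up to sign. This group is generated by their Picard--Lefschetz
transformations. The intersection form is nondegenerate on $V\otimes\Q$. A
vanishing cycle has self-intersection $0$ or $\pm2$, so the induced form
$\langle\,,\rangle$ on $V/2V$ is alternating. The transformation attached to
$\gamma\in\Delta$ acts on $V/2V$ by
$$T_\gamma(v)=v+\langle v,\gamma\rangle\gamma.$$
Put $\Delta_\delta=\{\ep\in\Delta\mid\langle\delta,\ep\rangle=1\}$ for
$\delta\in\Delta$. Its cardinality $k'$ is independent of $\delta$. If $k'>0$,
then $2\le k'<k$, since $T_\delta$ acts freely on $\Delta_\delta$. The next
lemma is of a standard kind in the theory of vanishing lattices [12].

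\ms\nin
{\bf Lemma~1.3.} {\it Assume $k'>0$.

\nin{\rm(i)} The monodromy group is transitive on the pairs $(\delta,\ep)$ with
$\ep\in\Delta_\delta$.

\nin{\rm(ii)} We have $\Delta_\delta\cap\Delta_\gamma\ne\emptyset$ for all
$\delta,\gamma\in\Delta$.}

\ms\nin
{\it Proof.}
(i) Let $\ep,\ep'\in\Delta_\delta$. Replacing $\ep'$ by $T_\delta\ep'$ if
necessary, we may assume $\langle\ep,\ep'\rangle=1$. Then
$\ep+\ep'=T_\ep\ep'\in\Delta$, and $T_{\ep+\ep'}$ fixes $\delta$ and sends $\ep$
to $\ep'$.

(ii) The span of $\Delta_\delta$ is stable under $T_\ep$ for
$\ep\in\Delta_\delta$, because it contains $\ep$. It is stable under the other
$T_\ep$, because they fix $\delta$. So it contains $\Delta$. As
$\Delta_\gamma\ne\emptyset$, it is not orthogonal to $\gamma$.

\ms
Fix hermitian metrics on $S$ and on the bundles which occur. For $p\in P$, let
$\rho(p)$ be the norm of the Hessian determinant. Locally $\rho$ is comparable
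with the absolute value of an equation of $R$.

\ms\nin
{\bf Lemma~1.4.} {\it There is $c>0$ with the following property. Let
$p=(x,s)\in P\setminus R$, and let $U_p\subset S$ be the ball with center $s$ and
radius $c\rho(p)^3$. Then the vanishing cycle of the node $x$ extends, up to
sign, to a single-valued flat family $\gamma_p$ over $U_p\setminus D$.}

\ms\nin
{\it Proof.}
Use finitely many charts of $Y$ and $S$ trivializing $L$ and $H$, so that all
the implied constants below are independent of $p$. In coordinates $z$ centered
at $x$, the equation of $Y_{s'}$ has the form
$$F_{s'}(z)=q(z)+O(|z|^3)+O(|s'-s|),$$
where $q$ is a quadratic form with bounded coefficients and $|\det q|$ is
comparable with $\rho=\rho(p)$. There is a linear map $\Lambda$ of norm
$O(\rho^{-1/2})$ with $q(\Lambda v)=\sum v_i^2$. Put $\tau=c_1\rho^{3/2}$ with
$c_1>0$ small. For $|v|<2$ and $|s'-s|<c_1^3\rho^3$ we get
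$$\textstyle\tau^{-2}F_{s'}(\tau\Lambda v)=\sum v_i^2+O(c_1).$$
For $c_1$ small enough, independently of $p$, this function has exactly one
critical point in the unit ball, this point is nondegenerate, and the zero set
is transversal to the unit sphere. So for $s'\notin D$ the zero sets in the unit
ball form a locally trivial family of Milnor fibers of a node. They have the
homotopy type of an $(n-1)$-sphere, whose class is $\pm\gamma_p$.

Near a general point of the branch of $D$ defined by $p$, this is the usual
vanishing cycle. Since $U_p\setminus D$ is connected, it is a vanishing cycle
everywhere.

\ms\nin
{\bf 1.5.~Lifting the dual variety.}
The class of $\gamma_p$ modulo $2$ is a section of $Z\to S$ over
$U_p\setminus D$. By normality it extends to an open embedding $U_p\to Z$. For
$p'$ close to $p$, the families $\gamma_p$ and $\gamma_{p'}$ agree near
$\pi(p')$. Taking the images of the centers, we get a holomorphic map
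$$\iota:P\setminus R\to Z$$
which lifts $\pi$ and lands in the locus where $Z\to S$ is \'etale. The same
holds for the connected covering $Z_q\to S$ defined by the vanishing cycles
modulo $qV$ and up to sign, for any integer $q\ge2$.

\ms\nin
{\bf 1.6.~Noncontracted components of $R$.}
Let $p=(x,s)$ be a general point of a noncontracted component of $R$. Then $p$ is
isolated in its fiber, and $d\pi$ has a one-dimensional kernel at $p$. So
$(Y_s,x)$ is an isolated singularity of corank $1$, that is, of type $A_\mu$ with
$\mu\ge2$. By the Morse lemma with parameters and the preparation theorem,
$Y_{s'}$ is given near $x$, for $s'$ in a ball $U$ around $s$, by
$$\textstyle\prod_{i=0}^{\mu}(y_1-z_i)+y_2^2+\cdots+y_n^2=0.\leqno(1.6.1)$$
Here the coordinates $y_i$ and the symmetric functions of the $z_i$ depend
holomorphically on $s'$. The middle homology of the smooth local fiber is
identified with $\widetilde H_0(\{z_0,\dots,z_\mu\})$, see [2].

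The polynomial $\prod(y_1-z_i)$ defines a smooth germ in the variables
$(y_1,s')$, because the linear system has no base point. So its monodromy group
is transitive. It is generated by transpositions, since a general singular
$Y_{s'}$ has only one node. Hence it is the full symmetric group, and every
$[z_i]-[z_j]$ with $i\ne j$ is a vanishing cycle. The cycles $[z_0]-[z_1]$ and
$[z_1]-[z_2]$ have intersection number $\pm1$. Therefore
$$\hbox{if $k'=0$, then every component of $R$ is contracted.}\leqno(1.6.2)$$

\ms\nin
{\bf 1.7.~Results on positivity.}
We use the following theorems.

(a) For a finite surjective morphism $Z\to S$ with $Z$ normal, there is a
projective birational morphism $X\to Z$ such that $X$ is $\Q$-factorial and
terminal and $K_X$ is nef over $S$ ([5], Th.~1.2). We call $X$ a minimal model of
$Z$. It is smooth in codimension $2$ ([14], 5.18). Each $K_X$-negative extremal
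ray contains a curve with $-K_X\cdot C\le2N$ ([14], 3.7), and $H\cdot C\ge1$ by
relative nefness. So $K_X+2NH$ is nef.

(b) Let $A$ be a nef Cartier divisor and $\mathcal F$ a coherent sheaf of rank
one on a projective variety of dimension $d$. Then
$h^0(\mathcal F(mA))=A^dm^d/d!+O(m^{d-1})$ ([17], 1.4.41).

(c) If $A_1,A_2$ are nef $\Q$-divisors on a projective variety of dimension $d$
and $A_1^d>d\,A_1^{d-1}A_2$, then $A_1-A_2$ is big (Siu's inequality, [17],
2.2.15).

(d) Let $\mu$ be a proper birational morphism of normal varieties and $\Theta$ a
$\Q$-Cartier divisor. If $-\Theta$ is $\mu$-nef and $\mu_*\Theta\ge0$, then
$\Theta\ge0$ ([14], 3.39).

(e) If an irreducible projective variety of dimension $>N$ has a finite morphism
to $S\times S$, then the inverse image of the diagonal is connected [10].

\section{Proof of Theorems 2 and 3}

\nin
{\bf 2.1.~Proof of Theorem~2.}
By hypothesis $k'>0$. The pairs $(\delta,\ep)$ with $\ep\in\Delta_\delta$ define
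a finite normal covering $Z'\to Z$ of degree $k'$, and $Z'$ is irreducible by
Lemma~(1.3)(i). Let $X$ and $X''$ be minimal models of $Z$ and $Z'$. Take a
smooth projective model $X'$ of $Z'$ with morphisms
$$\psi:X'\to X,\qquad\mu:X'\to X''.$$
Let $f:X\to S$ be the projection, with ramification divisor
$R_X\sim K_X+(N+1)H$. Put
$$A=K_X+2NH\sim R_X+(N-1)H,\qquad A'=K_{X'}+2NH.$$
Then $A$ is nef and big.

At a general point of $D$ the local monodromy is $T_\gamma$, where $\gamma$ is
the class of the vanishing cycle of the node. So a sheet $\delta$ is ramified
there if and only if $\langle\delta,\gamma\rangle=1$, and then the ramification
index is $2$. Among the prime divisors of $X$ dominating $D$, let $E=\sum E_i$ be
the sum of the ramified ones and $E^0$ the sum of the others. We have
$$E\le R_X,\qquad E\cdot H^{N-1}=k'\dv/2,\leqno(2.1.1)$$
and each $E_i$ has coefficient $1$ in $R_X$.

Consider the nef $\Q$-divisors $A_1=\psi^*A$ and $A_2=\mu^*(K_{X''}+2NH)$, and
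$$\Theta=(K_{X'}-\psi^*K_X)-(K_{X'}-\mu^*K_{X''})\sim_{\Q}A_2-A_1.$$
Since $X$ and $X''$ are terminal, the first bracket is effective, and the second
is effective and $\mu$-exceptional. Hence $A_2^N=\vol(A')$, and $\Theta\ge0$ by
(1.7)(d). It follows that $A_1^{N-1}A_2\le A_2^N$. By Proposition~(2.2) below,
$$N\,A_1^{N-1}A_2\le N\vol(A')<\lambda A^N=(\lambda/k')\,A_1^N.$$
So $(\lambda/k')A_1-A_2$ is big by (1.7)(c). Applying $\psi_*$, we see that
$$\lambda A-k'A-\psi_*\Theta\quad\hbox{is $\Q$-effective.}\leqno(2.1.2)$$

Take a component of $E^0$, given by a sheet $\delta$ with
$\langle\delta,\gamma\rangle=0$. By Lemma~(1.3)(ii) there is
$\ep\in\Delta_\delta\cap\Delta_\gamma$. Then $T_\gamma$ fixes $\delta$ and moves
$(\delta,\ep)$. So $\psi$ is ramified along a prime divisor dominating this
component. That divisor dominates $D$, and hence is not $\mu$-exceptional. Thus
$\psi_*\Theta\ge E^0$.

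Moreover $k'A-2E$ is $\Q$-effective, as $k'\ge2$. So (2.1.2) implies that
$\lambda A-2E-E^0$ is $\Q$-effective. The direct image of $2E+E^0$ on $Z$ is the
pull-back of $D$, and that of $A$ is linearly equivalent to $R_Z+(N-1)H$.
Theorem~2 is thus a consequence of the following.

\ms\nin
{\bf Proposition~2.2.} {\it In the notation of $(2.1)$,}
$$\vol(A')\le N^2k\,(10Nk)^{N-1}A^N.$$

\ms\nin
{\it Proof.}
Near a general point of $E_i$ we have $\langle\delta,\gamma\rangle=1$, so
$\delta\mapsto(\delta,\gamma)$ is a local section of $\psi$. It defines a prime
divisor $E'_i\subset X'$ which maps birationally to $E_i$, and $\psi$ is \'etale
at its general point. Put $E'=\sum E'_i$, and filter $H^0(X',mA')$ by
$$F^j=H^0(X',mA'-jE').$$
The ramification divisor of $X'\to S$ has $H$-degree at most $kk'\dv/2$. Using
$\dv\ge2$ and (2.1.1), we get
$$A'\cdot H^{N-1}\le kk'\dv/2+(N-1)kk'\le Nk\,E'\cdot H^{N-1}.$$
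Hence
$$F^j=0\quad\hbox{for}\ \ j>Nkm.\leqno(2.2.1)$$

Fix $i$, and let $\nu:B\to X$ be the normalization of $E_i$ with a closed subset
of codimension $\ge2$ removed. We choose this subset so that $B$ is smooth,
$\nu(B)$ lies in the smooth locus of $X$, the rational map
$\beta=\pi^{-1}f\nu:B\to P$ is a morphism, and
$$\N={\rm Ker}(\nu^*\Omega^1_X\to\Omega^1_B)$$
is a line subbundle. The second condition can be met because $X$ is smooth in
codimension $2$. For line bundles on $B$, write $M_1\preceq M_2$ if $M_2-M_1$
has a nonzero section. Omitting $\nu^*$, we have
$$\N\preceq A,\qquad\beta^*R\preceq2A.\leqno(2.2.2)$$
Indeed, $\det(\nu^*\Omega_X^1/\N)=K_X-\N$ receives a nonzero map from the
pull-back of $\Omega_S^{N-1}$, and $\Omega_S^{N-1}(N)$ is globally generated.
This gives the first relation. For the second, use in turn (1.1.2), the generic
finiteness of $\beta$, adjunction, and the fact that $R_X-E_i$ is effective and
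does not contain $E_i$:
$$\beta^*R\preceq\beta^*K_{P/S}\preceq K_B+(N+1)H\preceq R_X+E_i\preceq2R_X
\preceq2A.$$

Let $\sigma\in F^j$. Its term of order $j$ along $E'_i$ is a rational section
$\sigma_j$ of $\OO_B(mA)\otimes\N^{\otimes j}$. We claim that
$$\hbox{the poles of $\sigma_j$ are bounded by $3(Nm+j)\,\beta^*R$.}
\leqno(2.2.3)$$
Fix $b\in B$, coordinates $w$ on $X$ around $\nu(b)$, and a trivialization of
$H$ there. Let $b'$ be a general point near $b$, and $p=\beta(b')$. The constants
below do not depend on $b'$. There is $c'>0$ such that $f$ maps the coordinate
ball $U'$ with center $\nu(b')$ and radius $\epsilon=c'\rho(p)^3$ into $U_p$.

On the connected set $U'\setminus f^{-1}(D)$ we have two flat families of
elements of $\Delta$. One is the tautological family $\delta$, and the other is
the class of $\gamma_p$ from Lemma~(1.4). Their product is $1$ near $\nu(b')$,
hence everywhere. So $(\delta,\gamma_p)$ is a section of $\psi$ over the
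complement of a proper analytic subset of $U'$. The connected component of
$\psi^{-1}(U')$ containing this section is proper and bimeromorphic over $U'$,
and contains the point of $E'_i$ over $\nu(b')$.

The restriction of $\sigma$ to this component is a holomorphic $m$-canonical form
on $U'$ outside codimension $2$, hence on all of $U'$. Write it as
$u\,(dw_1\wedge\cdots\wedge dw_N)^{\otimes m}$. Changing variables, we have
$$\int_{U'}|u|^{2/m}\le C_1\int_{X'}\|\sigma\|^{2/m}<\infty,$$
where $\|\sigma\|^{2/m}$ is the continuous volume form on $X'$ defined by
$\sigma$ and the metric on $H$. Since $|u|^{2/m}$ is plurisubharmonic, the mean
value inequality gives $|u|\le C_2\,\epsilon^{-Nm}$ on the ball of radius
$\epsilon/2$. Now $\sigma_j(b')$ is the Taylor term of order $j$ of $u$ at the
center, and $\N$ is a subbundle of $\nu^*\Omega_X^1$. So Cauchy's inequality gives
$$|\sigma_j(b')|\le C_3\,\epsilon^{-Nm-j}=C_4\,\rho(\beta(b'))^{-3(Nm+j)}.$$
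This holds on a dense subset of a neighborhood of $b$, and (2.2.3) follows.

By (2.2.2--3), the space of the $\sigma_j$ embeds in $H^0(B,(m+6Nm+7j)A)$. For
$j\le Nkm$ the coefficient is at most $10Nkm$, since $k\ge3$. If $\sigma_j=0$
for every $i$, then $\sigma\in F^{j+1}$. On the normalization of $E_i$, apply
(1.7)(b) to the reflexive extensions of the sheaves $\OO_B(lA)$, for $l$ in each
residue class modulo the Cartier index of $A$. Uniformly in $j\le Nkm$ we get
$$\dim F^j/F^{j+1}\le\frac{(10Nkm)^{N-1}}{(N-1)!}\,A^{N-1}\cdot E+O(m^{N-2}).$$
Finally $A^{N-1}\cdot E\le A^N$, since $A$ is nef and $A-E$ is $\Q$-effective.
Summing over $j$ and using (2.2.1), we obtain the proposition.

\ms\nin
{\bf 2.3.~Proof of Theorem~3.}
The hypothesis gives a $\Q$-divisor $\Gamma_0\sim_{\Q}K_{P/S}-tH$ on $P$ whose
components with negative coefficient are all contracted. Choose a member $G_0$ of
$|L+H|$, and define
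$$\Gamma_g=\Gamma_{g-1}+2\cdot3^{g-1}(R+G_0)\sim_{\Q}3^gK_{P/S}-tH.$$
Every contracted divisor is a component of $R$. So Lemma~(2.4) below shows, by
induction on $g$, that $\Gamma_g$ has nonnegative coefficient along every prime
divisor whose image has dimension $\ge N-2-g$. The fibers of $\pi$ have dimension
at most $n$. Hence $\Gamma_n$ is effective.

Let $\ell$ be a general line in a general fiber of $P\to Y$. Then
$H\cdot\ell=1$, and $K_{P/S}\cdot\ell=n+1$ by (1.1.2). So
$0\le\Gamma_n\cdot\ell=3^n(n+1)-t$.

\ms\nin
{\bf Lemma~2.4.} {\it Let $\Sigma\subset S$ be the image of a contracted divisor,
and let $\Xi$ be the sum of the prime divisors of $P$ with image $\Sigma$. Let
$\Gamma\sim_{\Q}aK_{P/S}-tH$ with $a\ge0$. Assume that $\Gamma$ has nonnegative
coefficient along every prime divisor whose image has dimension $>\dim\Sigma$.
Then the coefficients of $\Gamma$ along $\Xi$ are at least $-2a$.}

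\ms\nin
{\it Proof.}
Write $\dim\Sigma=N-2-g$ with $g\ge1$. Let $S_0\subset S$ be a general linear
subspace of dimension $g+2$. It is transversal to $\pi$, so
$P_0=\pi^{-1}(S_0)$ is smooth of dimension $g+1$. It meets $\Sigma$ transversally
at a general point $o$ of $\Sigma$. Choose coordinates with $o=(1:0:\cdots:0)$
and $S_0=\{s_i=0\ (i>g+2)\}$, and normalize $s_0=1$. Let $F\subset P_0$ be the
scheme-theoretic fiber over $o$. By (1.1.1) we have near $F$
$$\textstyle\sum_{i=1}^{g+2}x_i\,ds_i=0\quad\hbox{on }P_0.\leqno(2.4.1)$$

By transversality, a covector of $S$ which annihilates the image of $d\pi$ and
the tangent space of $S_0$ is zero. So $\eta=(x_1:\cdots:x_{g+2})$ is a morphism
near $F$, with $\eta^*\OO(1)=L$. We first show that
$$\eta:F\to\P^{g+1}\quad\hbox{is a closed embedding.}\leqno(2.4.2)$$
The components of $\pi^{-1}(\Sigma)$ meeting $F$ dominate $\Sigma$. By generic
smoothness and (1.1.1), the covector $\sum x_i\,ds_i$ annihilates $T_o\Sigma$ for
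every $x\in F$. So it is determined by its restriction to $T_oS_0$, and $\eta$ is
injective on $F$. Next let $\dot x$ be a tangent vector of $F$. Since
$\sum dx_i\wedge ds_i=0$ on $P$, the covector $\sum\dot x_i\,ds_i$ annihilates the
image of $d\pi$. If $d\eta(\dot x)=0$, then after subtracting a multiple of $x$ it
also annihilates $T_oS_0$, so it vanishes. As $x_0=0$ on $F$, we get $\dot x=0$.
This proves (2.4.2).

Let $G\subset F$ be the greatest common divisor of $s_1,\dots,s_{g+2}$ on $P_0$,
and let $G_j$ be its reduced irreducible components. Near $F$, its support is
$\Xi\cap P_0$, and every component of $\Xi$ contains some $G_j$. As $G$ is
Cohen--Macaulay of pure dimension $g$, it is identified by $\eta$ with a
hypersurface of some degree $e$ in $\P^{g+1}$. Adjunction in $P_0$ and in
$\P^{g+1}$ gives
$$(K_{P_0}+G)|_G=\OO_G(e-g-2).\leqno(2.4.3)$$

Cut $P_0$ by $g-1$ general members of $|L|$. We get a smooth surface $Q$, and
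$\pi$ is generically finite on each of its components. The curves
$C_j=G_j\cap Q$ are mapped to $o$, so their intersection matrix is negative
definite.

The divisor $G$ is reduced. Indeed, suppose $2G_j\le G$. By (2.4.2) the scheme
$2G_j$ is also the double of $G_j$ in $\P^{g+1}$. So $G_j$ has the same conormal
sheaf in $P_0$ and in $\P^{g+1}$. This gives $C_j^2>0$, a contradiction.

Let $u$ be a local equation of $G$, and write $s_i=us_i'$. Trivialize $L$ locally,
and put $\varphi=\sum_{i=1}^{g+2}x_is_i$. By (2.4.1) we have
$d\varphi=\sum s_i\,dx_i$. So $\varphi$ and $d\varphi$ vanish on the reduced
divisor $G$, and $\varphi=u^2\chi$ with $\chi$ holomorphic. Thus
$$\textstyle\sum x_is_i'=u\chi,\qquad\sum s_i'\,dx_i=2\chi\,du+u\,d\chi.$$
By the first equation and the Euler sequence, $(s'_i)|_G$ is a global section of
$\Omega^1_{\P^{g+1}}(1)\otimes\OO_{P_0}(-G)|_G$. By the second, its image in
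$\Omega^1_G(1)\otimes\OO_{P_0}(-G)$ is zero. Since $G$ is a reduced hypersurface,
the sequence
$$0\to\OO_G(-e)\to\Omega^1_{\P^{g+1}}|_G\to\Omega^1_G\to0$$
is exact. So we get a section of $\OO_G(1-e)\otimes\OO_{P_0}(-G)$. It is nonzero
on each $G_j$ by the definition of $G$. Hence
$G\cdot C_j\le(1-e)\,L\cdot C_j$, and with (2.4.3) this gives
$$(K_{P_0}+2G)\cdot C_j\le-(g+1)\,L\cdot C_j<0.$$

Now $\Xi|_{P_0}=G$ near $F$, since both are reduced, and $H\cdot C_j=0$. Therefore
$(\Gamma+2a\Xi)\cdot C_j\le0$ for all $j$. A component of $\Gamma$ with negative
coefficient which is not in $\Xi$ does not meet $F$, because $o$ is general in
$\Sigma$. So near $F$ the restriction of $\Gamma+2a\Xi$ to $Q$ is $\sum c_jC_j$
plus an effective divisor containing no $C_j$, where the $c_j$ are its
coefficients along $\Xi$. It follows that $(\sum c_jC_j)\cdot C_l\le0$ for all
$l$. By negative definiteness all the $c_j$ are nonnegative.

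\section{Proof of Theorem 1 and Corollaries 1--2}

\nin
{\bf 3.1.~Proof of Theorem~1.}
By (1.1.3) it is enough to bound $\dv$.

\ms
{\it Case $k'>0$.}
Put $t=\dv-\lambda(N-1)$. We will show
$$t\le3^{n+1}(n+1)\lambda k.\leqno(3.1.1)$$
We may assume $t>0$. By Theorem~2 there are $m>0$ and a nonzero rational section
$\sigma$ of $\OO_Z(-mtH)$ with poles bounded by $lR_Z$, where $l=m\lambda$.

The closure of $\iota(P\setminus R)$ is a prime divisor of $H$-degree $\dv$ which
is not contained in $R_Z$, see (1.5). Let $j\ge0$ be the order of $\sigma$ along
it. Since $R_Z\cdot H^{N-1}=k'\dv/2$, we have $j\le lk/2$. The section $\sigma$ is
holomorphic near $\iota(P\setminus R)$. So its term of order $j$ is a nonzero
rational section $\sigma_j$ of $\OO_P(-mtH-j(L+H))$ which is regular outside $R$.
We claim that
$$\hbox{along noncontracted divisors, the poles of $\sigma_j$ are bounded by
$(2l+3j)R$.}\leqno(3.1.2)$$

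Take $p$ and $U$ as in (1.6). Let $\widetilde U\to U$ be the normal Galois
covering on which the $z_i$ become single-valued. The cycle $[z_0]-[z_1]$ defines
a map $\widetilde U\to Z$. Consider a prime divisor of $\widetilde U$ which is
mapped into $R_Z$. Its local monodromy moves the pair $\{z_0,z_1\}$, so it
exchanges $z_0$ or $z_1$ with some $z_i$, $i\ge2$. Along this divisor
$\widetilde U\to Z$ is unramified, as both coverings have ramification index $2$
over $S$, and the function
$$\textstyle h=\prod_{i\ge2}(z_0-z_i)(z_1-z_i)$$
vanishes. So $h^l\sigma$ is holomorphic on $\widetilde U$. It is bounded after
shrinking $U$.

Let $p'\in P\setminus R$ be close to $p$. Number the roots so that its node is
given by $z_0=z_1$. The spheres constructed in Lemma~(1.4) for $p'$ lie in the
neighborhood where (1.6.1) holds. Their class in the local fiber is
$\pm([z_0]-[z_1])$, and this class determines the pair $\{z_0,z_1\}$. So this pair
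is single-valued on $U_{p'}\setminus D$.

Thus $h$ and $\sigma$ define holomorphic functions on $U_{p'}$, and $h^l\sigma$ is
bounded there independently of $p'$. By (1.6.1), the value of $|h|$ at the center
is comparable with $\rho(p')^2$. Cauchy's inequality gives
$$\rho(p')^{2l}\,|\sigma_j(p')|\le C\rho(p')^{-3j},$$
which proves (3.1.2).

We have $2l+3j\le3lk$. By (1.1.2) and (3.1.2), the divisor $3lkK_{P/S}-mtH$ is
linearly equivalent to one whose negative part is contracted. Its direct image on
$\tD$ is therefore $\Q$-effective, and Theorem~3 gives (3.1.1). Finally,
$N=2n+1\le5n/2$ implies
$$\dv\le3^{n+1}N\lambda k=\frac{N^2}{10}\,\bigl(10\sqrt3\,Nk\bigr)^{N+1}
\le(100\,nk)^{2n+2}.$$

\ms
{\it Case $k'=0$.}
Here we argue as in [11]. By (1.6.2), a general plane $\Pi\subset S$ does not meet
$\pi(R)$. So $C=\pi^{-1}(\Pi)$ is a smooth irreducible complete curve in
$P\setminus R$. By (1.5) it lifts to the \'etale locus of $Z_q\to S$ for every
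$q$. The graph of this lifting is open and closed in $C\times_SZ_q$, which is
connected by (1.7)(e). Hence $Z_q\to S$ has degree $1$.

As this holds for all $q$, there is only one vanishing cycle $\pm\delta$ in $V$.
Since $r>0$ and the intersection form is nondegenerate, $\delta\cdot\delta\ne0$.
So no $Y_s$ has two nodes, because their vanishing spheres would be disjoint. Thus
$C\to\Pi$ is an injective immersion, and $D$ is smooth in codimension $1$. By
adjunction $K_{\tD}+(N+1-\dv)H\sim0$. Theorem~3 gives $\dv\le3^n(n+1)$, and
Theorem~1 is proved.

\ms\nin
{\bf 3.2.~Proof of Corollaries~1 and 2.}
The smooth $n$-dimensional subvarieties of $\P^{2n+1}$ of bounded degree are
parametrized by a scheme of finite type, and so are their Lefschetz pencils. The
vanishing lattice and the monodromy group are locally constant in a family of
Lefschetz pencils. So Corollary~1 follows from Theorem~1.

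For Corollary~2 it remains to consider $r=0$. If $L$ is a product of two very
ample line bundles, then $(Y,L)=(\P^n,\OO(2))$ by [6], Th.~6. We check that
$r=0$ cannot occur if $Y$ is not uniruled.

If $D$ is not a hypersurface, then by biduality the general fibers of $\pi$ are
linear spaces of positive dimension, and $Y$ is uniruled. If $D$ is a
hypersurface and $r=0$, the curves $C=\pi^{-1}(\Pi)$ satisfy $R\cdot C=0$ by
(1.6.2). Then $K_Y\cdot C<0$ by (1.1.2). Their images pass through a general point
of $Y$, so $Y$ is uniruled by the criterion of Miyaoka and Mori [19].

\section{Application}

\nin
{\bf 4.1.~Proof of Theorem~4.}
Put $Y=\P(\E)$ and $L=\OO_Y(1)$, so that $n=m+e-1$. A general section of $\E$
defines a smooth $Y_s\in|L|$, and $Y\setminus Y_s\to M\setminus W$ is a Zariski
locally trivial bundle of affine spaces of dimension $e-1$. So the Hodge
polynomials satisfy
$$h_{Y_s}(u,v)-h_Y(u,v)=(uv)^{e-1}\bigl(h_W(u,v)-h_M(u,v)\bigr).\leqno(4.1.1)$$
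In degree $n-1$ this gives $r=b_{m-e}(W)-b_{m-e}(M)$. By Corollary~1 the embedded
varieties $Y\subset\P^N$ form a bounded set.

The fibers of $Y\to M$ are linear spaces with trivial normal bundle. So $M$ is a
connected component of the scheme of $(e-1)$-planes in $Y$, and $\E$ is the
restriction of the tautological quotient bundle. The relative scheme of
$(e-1)$-planes of a bounded family is of finite type. Hence the pairs $(M,\E)$
form a bounded set.

If $e=m$, then $W$ consists of $c$ points and $r=c-1$. By (4.1.1) the vanishing
cohomology has type $(m-1,m-1)$. It is primitive, so its intersection form is
definite. The vanishing cycles then form an irreducible root system of type $A$,
$D$ or $E$ and rank $r$, which has at most $4r^2$ roots. So $k\le2c^2$, and
Theorem~1 with $n=2m-1$ gives the stated bound.

\ms\nin
{\bf Remarks~4.2.}
(i) Corollary~1 fails if $L$ is only ample and base point free. Let $M\to\P^m$ be
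a smooth double covering, and let $\E$ be the pull-back of $\OO(1)^{\oplus m}$.
Then $r=1$ for $Y=\P(\E)$, whatever the degree of the branch divisor.

\ms
(ii) The bound on $\dv$ is not a property of the local system alone. For general
forms $a,b$ of degrees $2q,3q$ on $S$, the roots of $z^3+az+b$ define a local
system of rank $2$. Its local monodromies are reflections along an irreducible
hypersurface of degree $6q$. It is Theorem~3 that uses the geometry of the dual
of a smooth variety.

\ms
(iii) If the intersection form on $V$ is definite, then $k\le2r^2$ as in (4.1),
and the bounds of Theorem~1 are polynomial in $r$. The exponent in the bound for
$L^n$ must grow with $n$: for $\E=\OO(1)^{\oplus(m-1)}\oplus\OO(c)$ on $\P^m$, we
have $r=c-1$ and $\deg\P(\E)\ge c^m$. In general our bound is exponential in $r$,
because the proof passes through a finite covering. We do not know whether the
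logarithm in (0.1) can always be replaced by a positive power of $L^n$.

\end{document}
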